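\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{introtheorem}{Theorem}

\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\SW}{\mathcal{SW}}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\wt}{\widetilde}

\title[Rim tori and smoothly extendable mapping classes]{Smoothly extendable mapping classes of rim-surgered fibers and of plane curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

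\begin{abstract}
We use rim tori to determine the smoothly extendable mapping classes for two families of surfaces in \(4\)-manifolds. First, for every \(g\ge3\), we construct genus-\(g\) surfaces for which every mapping class extends to a homeomorphism of the ambient manifold, while no nontrivial mapping class extends to a diffeomorphism. They are exotic copies of a single smoothly flexible symplectic surface. Second, for a smooth plane curve \(C_d\) of degree \(d\ge5\), we prove that
\[
E^\infty(\CP^2,C_d)=\Mod(C_d)[\phi_d],
\]
the stabilizer of the canonical \((d-3)\)-spin structure. Thus a mapping class of a plane curve extends smoothly exactly when it is the monodromy of a family of plane curves. We also show that a nonseparating curve on \(C_d\) is a vanishing cycle exactly when it bounds a smooth disk of framing \(-1\) in the complement.
\end{abstract}
\maketitle

\section{Introduction}

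An embedding of a closed oriented surface \(F\) in an oriented \(4\)-manifold \(X\) singles out two subgroups
\[
E^\infty(X,F)\subseteq E^0(X,F)\subseteq\Mod(F).
\]
They consist of the mapping classes induced by diffeomorphisms, respectively homeomorphisms, of the pair. Their study is the subject of Problem~4.39 of the K3 list \cite{K3}. In either category, the surface is called \emph{flexible} if its extendable subgroup is all of \(\Mod(F)\), and \emph{rigid} if that subgroup is trivial. For an unknotted surface in \(S^4\), the extendable subgroup is the stabilizer of the Rokhlin quadratic form, by Montesinos \cite{Mon} and Hirose \cite{Hir02}. Hirose \cite{Hir05} also showed that smooth plane curves of degree \(3\) and \(4\) are flexible, and used the Rokhlin form to show that those of odd degree at least \(5\) are not.

Recently, Niu \cite{Niu1} studied rim surgery on an unknotted surface along a curve \(a\). The key observation there is that the rim torus of \(a\) records the functional \(c\mapsto a\cdot c\) on the surface. An extendable mapping class must therefore preserve \(\pm[a]\), while the Torelli group is not constrained. By iterating the surgery, Niu \cite{Niu2} obtained surfaces which are rigid in both categories. Baykur and Sunukjian \cite{BS} combined iterated rim surgery with relative Seiberg--Witten invariants to produce exotic surfaces with the same topological symmetries and fewer and fewer smooth ones. Their restrictions are projective and homological. In genus one they leave only the hyperelliptic involution undecided, and in higher genus they do not control the Torelli group. On the flexible side, Pyronneau \cite{Pyr} treats surfaces with simply connected complement in the topological category. Lehman and Lewis \cite{LL} prove flexibility results for algebraic curves, topologically and after one stabilization.

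This paper addresses two problems which require smooth obstructions going beyond the action on homology. Can a topologically flexible surface be smoothly rigid? Which mapping classes of a plane curve of degree at least \(5\) extend smoothly? Our first theorem answers the first question.

\begin{introtheorem}\label{thm:rigid}
Let \(g\ge3\). There are a closed symplectic \(4\)-manifold \(X\), a smoothly flexible symplectic surface \(F\subset X\) of genus \(g\), and smooth surfaces \(F_1,F_2,\ldots\subset X\) obtained from \(F\) by iterated rim surgery, such that every pair \((X,F_n)\) is homeomorphic to \((X,F)\) and
\[
E^0(X,F_n)=\Mod(F_n),
\qquad
E^\infty(X,F_n)=\{1\}.
\]
No two of the oriented pairs \((X,F_n)\) are diffeomorphic.
\end{introtheorem}

Here \(X\) is a surface bundle blown up once, and \(F\) is the proper transform of a fiber. The infinite fundamental group of \(X\) is essential to the proof. We do not decide whether such surfaces exist in simply connected \(4\)-manifolds.

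The main step is Proposition~\ref{prop:upper}. It applies Niu's mechanism in all sufficiently large finite covers at once. In each cover, a diffeomorphism has to preserve the rim classes of the lifts of the surgery curve, and together these homological conditions determine the isotopy class of the curve. This works only if the lifted rim tori are homologically essential. We ensure this by choosing a bundle whose monodromy is the whole mapping class group.

For the second question, let \(C\) be a smooth curve in a simply connected smooth projective surface \(X\), and let \(r\ge1\) divide the adjoint class \(K_X+C\). Adjunction gives an \(r\)-spin structure \(\phi\) on \(C\), that is, a winding-number function with values in \(\Z/r\). Write \(\Mod(C)[\phi]\) for its stabilizer. For a plane curve \(C_d\) of degree \(d\), we take \(r=d-3\) and write \(\phi_d\).

\begin{introtheorem}\label{thm:plane}
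If \(C\) is a smooth very ample curve in a simply connected smooth projective surface \(X\), then
\[
E^\infty(X,C)\subseteq\Mod(C)[\phi].
\]
For a smooth plane curve of degree \(d\ge5\),
\[
E^\infty(\CP^2,C_d)=\Mod(C_d)[\phi_d],
\]
and this is the monodromy group of the family of smooth plane curves of degree \(d\).
\end{introtheorem}

The Rokhlin form is not defined on \(C_d\) when \(d\) is even, and it sees only the reduction of \(\phi_d\) modulo \(2\) when \(d\) is odd. We know of no earlier smooth obstruction which goes further. The new part of Theorem~\ref{thm:plane} is the upper bound. The lower bound is the computation of the monodromy group by Salter \cite{Sal} and Calderon--Salter \cite{CS}. In the same way, the upper bound is an equality whenever the monodromy group is known to be \(\Mod(C)[\phi]\), as for the sufficiently ample systems of Banerjee and Salter \cite{BaS}. Donaldson \cite{Don} asked which curves are vanishing cycles. Corollary~\ref{cor:vanishing} shows that, for plane curves, the answer depends only on the smooth topology of the pair.

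The upper bound again comes from the pairing between a rim torus and a curve on the surface. A disk of framing \(-1\) doubles to a sphere of square \(-2\) in a twisted symplectic sum. Deforming the symplectic class by a rim class makes the area of this sphere zero, and Taubes's theorem then forces the winding number to vanish.

Several ingredients are borrowed. Fintushel and Stern \cite{FS97} introduced rim surgery and detected it through symplectic sums, and the use of iterated rim surgery to remove smooth symmetries is due to Baykur and Sunukjian \cite{BS}. The principle that the homology of finite covers detects curves and mapping classes appears, for example, in work of Koberda \cite{Kob}. Proposition~\ref{prop:winding} is a relative of the slice--Bennequin inequality in Stein surfaces \cite{AM,LM}.

\medskip
\noindent\textbf{Organization.}
Section~\ref{sec:prelim} sets up notation and states the results which we quote. Section~\ref{sec:model} constructs the surfaces of Theorem~\ref{thm:rigid} and finds their topological type. Section~\ref{sec:covers} computes rim classes in finite covers, and Section~\ref{sec:upper} derives the smooth upper bound for these surfaces. Section~\ref{sec:winding} proves that a disk of framing \(-1\) has winding number zero, and Section~\ref{sec:algebraic} applies this to algebraic curves. Section~\ref{sec:proofs} assembles the two main theorems and characterizes vanishing cycles.

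\section{Preliminaries and notation}\label{sec:prelim}

\subsection{Maps of pairs}
Maps of pairs preserve the orientations of both the \(4\)-manifold and the surface. By uniqueness of tubular neighborhoods, a diffeomorphism of pairs can be isotoped, without changing it on the surface, to an isomorphism of oriented normal disk bundles near the surface. We always assume that this has been done. A \emph{lift} of a curve to a finite cover is a component of its preimage.

\subsection{Rim tori and rim surgery}\label{ss:rim}
Let \(\nu F\) be the normal disk bundle of \(F\), let \(Y=\partial\nu F\), and let \(\beta\) be the circle fiber of \(Y\). The \emph{rim torus} \(R_a\subset Y\) of an oriented simple closed curve \(a\subset F\) is the preimage of \(a\). The assignment \(a\mapsto[R_a]\) extends to a homomorphism \(H_1(F)\to H_2(Y)\), written \(x\mapsto R_x\). With suitable orientations, every loop \(\widehat e\subset Y\) lying over a loop \(e\subset F\) satisfies
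\begin{equation}\label{eq:rim-pairing}
R_x\cdot\widehat e=x\cdot e.
\end{equation}
This is the homological counterpart of the boundary formula of \cite{Niu1}.

Choose a section \(\alpha\subset R_a\) over \(a\), and place \(R_a\) in the middle level of \(Y\times[0,1]\). For a knot \(J\) with exterior \(E(J)\), let \(U(a,J)\) be obtained from \(Y\times[0,1]\) by replacing \(\nu R_a\) with \(S^1_s\times E(J)\). The circle \(s\), the meridian \(\mu_J\) and the longitude \(\lambda_J\) are glued to \(\alpha\), \(\beta\) and the meridian of \(R_a\), respectively. There is a diffeomorphism
\begin{equation}\label{eq:absorb}
U(a,J)\cup\nu F\cong\nu F
\end{equation}
which is the identity on the boundary. The image of the zero section is the surface obtained from \(F\) by rim surgery \cite{FS97}.

\subsection{Symplectic sums and Seiberg--Witten invariants}
A \emph{gluing} of two surface exteriors is an orientation-reversing isomorphism of their boundary circle bundles which covers an orientation-preserving diffeomorphism of the surfaces.

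\begin{theorem}[Gompf \cite{Gom}]\label{thm:gompf}
Let \(C_i\subset X_i\), \(i=1,2\), be closed connected symplectic surfaces in symplectic \(4\)-manifolds. Suppose that they have the same genus and area, and opposite self-intersections. For every gluing, the union of their exteriors has a symplectic form which agrees with the given forms away from a neighborhood of the gluing hypersurface.
\end{theorem}

Let \(Z\) be a closed oriented \(4\)-manifold with \(b^+(Z)>1\), and put \(A(Z)=H_2(Z;\Z)/\text{torsion}\). We record its Seiberg--Witten invariants as
\[
\SW_Z=\sum_{\mathfrak s}SW_Z(\mathfrak s)\,t^{PD\,c_1(\mathfrak s)}\in\Z[A(Z)],
\]
where the sum runs over the spin\(^c\) structures of expected dimension zero. This element is a diffeomorphism invariant up to sign.

\begin{theorem}[Taubes \cite{T94,T95}]\label{thm:taubes}
Let \((Z,\omega)\) be a closed symplectic \(4\)-manifold with \(b^+(Z)>1\) and canonical spin\(^c\) structure \(\mathfrak s_\omega\). Then \(SW_Z(\mathfrak s_\omega)=\pm1\). If \(SW_Z(\mathfrak s)\ne0\) and \(c_1(\mathfrak s)\cdot[\omega]=c_1(\mathfrak s_\omega)\cdot[\omega]\), then \(\mathfrak s=\mathfrak s_\omega\).
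\end{theorem}

The next formula is due to Fintushel and Stern \cite{FS98}. In this generality it follows from the gluing theorem of Taubes \cite{T01} and the theorem of Meng and Taubes \cite{MT}.

\begin{theorem}[knot-surgery formula]\label{thm:FS}
Let \(b^+(Z)>1\), and let \(T\subset Z\) be a torus of square zero with \([T]\ne0\) in \(A(Z)\). Let \(Z_J\) be obtained by replacing \(\nu T\) with \(S^1\times E(J)\), so that \(\lambda_J\) is glued to the meridian of \(T\). Under the natural identification \(A(Z_J)=A(Z)\),
\[
\SW_{Z_J}=\pm\SW_Z\cdot\Delta_J(t^{2[T]}),
\]
where \(\Delta_J\) is the symmetrized Alexander polynomial.
\end{theorem}

The natural identification is induced by collapsing \(E(J)\) onto the unknot exterior. In particular, it matches classes represented away from the surgery region.

\section{The surfaces and their topological type}\label{sec:model}

Fix a closed oriented surface \(\Sigma\) of genus \(g\ge3\) with a basepoint \(*\), and put \(\pi=\pi_1(\Sigma,*)\). Choose diffeomorphisms \(f_1,\dots,f_n\) fixing \(*\) which generate \(\Mod(\Sigma,*)\). Let
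\[
\Gamma=\Bigl\langle x_1,y_1,\dots,x_n,y_n\ \Bigm|\ \prod_i[x_i,y_i]\Bigr\rangle
\]
act on \(\Sigma\) by \(x_i\mapsto f_i\) and \(y_i\mapsto\mathrm{id}\). Let \(B\) be the associated \(\Sigma\)-bundle over a closed surface of genus \(n\). It has a symplectic form with symplectic fibers \cite{Thu}.

Blow up a point on a fiber. Let \(X\) be the resulting symplectic manifold and let \(F\) be the proper transform of the fiber, which we identify with \(\Sigma\). Then
\[
F\cdot F=-1,
\qquad
G:=\pi_1(X)=\pi\rtimes\Gamma.
\]
Write \(N\) for the exterior of \(F\).

\begin{lemma}\label{lem:flexible}
The surface \(F\subset X\) is smoothly flexible.
\end{lemma}

\begin{proof}
Every mapping class is the monodromy of a loop in the base of \(B\). Choose an isotopy of the base which drags the basepoint around this loop, and lift it to \(B\). The time-one map preserves the chosen fiber and induces the given class on it. After an isotopy through diffeomorphisms of the pair, this map is the identity near the point to be blown up. It then extends over \((X,F)\).
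\end{proof}

For an integer \(p\ge1\), fix a knot \(J_p\) with Alexander polynomial
\[
\Delta_p(t)=(pt-p-1)(pt^{-1}-p-1).
\]
A twist knot will do.

\begin{definition}[surgery system]\label{def:system}
A surgery system is a finite sequence
\[
\ba=\bigl((a_1,p_1),\dots,(a_k,p_k)\bigr),
\]
where the \(a_i\subset\Sigma\) are nonseparating simple closed curves and the \(p_i\) are distinct positive integers. The curves may intersect. Stack the corresponding cobordisms on the boundary of \(N\) to form
\[
N_\ba=N\cup U(a_1,J_{p_1})\cup\dots\cup U(a_k,J_{p_k}).
\]
Applying \eqref{eq:absorb} \(k\) times identifies \(N_\ba\cup\nu F\) with \(X\), by the identity on \(N\). We write \(F_\ba\subset X\) for the image of the zero section. It is marked by \(\Sigma\), and its exterior is \(N_\ba\).
\end{definition}

To find the topological type of \(F_\ba\), we use the following case of the classification of \(4\)-manifolds with infinite cyclic fundamental group. Put \(\Lambda=\Z[\Z]\).

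\begin{theorem}[Conway--Powell {\cite[Theorem~1.10]{CP}}]\label{thm:CP}
Let \(V_0,V_1\) be compact oriented spin \(4\)-manifolds with fundamental group \(\Z\) and connected boundary. Suppose that \(\pi_1(\partial V_i)\to\pi_1(V_i)\) is onto and that \(H_1(\partial V_i;\Lambda)\) is \(\Lambda\)-torsion. Let \(\theta:\partial V_0\to\partial V_1\) be an orientation-preserving homeomorphism compatible with the maps to \(\Z\). If an isometry of the equivariant intersection forms induces \(\theta_*\) on
\[
H_1(\partial V_i;\Lambda)=\operatorname{coker}\bigl(H_2(V_i;\Lambda)\to H_2(V_i,\partial V_i;\Lambda)\bigr),
\]
then \(\theta\) extends to a homeomorphism \(V_0\to V_1\).
\end{theorem}

\begin{lemma}[one framed handle]\label{lem:fishtail}
Let \(V_J\) be obtained from \(S^1_s\times E(J)\) by attaching a \(2\)-handle along \(\{s_0\}\times\mu_J\), with framing \(-1\) relative to the product framing. Let \(O\) be the unknot. The natural identification \(\partial V_J=\partial V_O\) extends to a homeomorphism \(V_J\to V_O\).
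\end{lemma}

\begin{proof}
The meridian normally generates the knot group, so \(\pi_1(V_J)=\Z\langle s\rangle\). The two spin structures on \(E(J)\) differ along \(\mu_J\), so one of them gives a spin structure which extends over the handle. The boundary is a torus bundle over \(S^1_s\) whose monodromy is a Dehn twist. It is therefore connected, its fundamental group surjects onto \(\Z\), and \(H_1(\partial V_J;\Lambda)\cong\Z^2\) is \(\Lambda\)-torsion.

Choose a map \(E(J)\to E(O)\) which is a homeomorphism on the boundary and matches meridians and longitudes. It is an integral homology equivalence. Take its product with \(S^1_s\) and extend by the identity over the handle. This gives a map \(V_J\to V_O\) inducing an isomorphism on fundamental groups. The universal cover of \(V_J\) is \(\R\times E(J)\) with a sequence of \(2\)-handles attached. By Mayer--Vietoris, the map is a homology equivalence on universal covers, and hence a homotopy equivalence.

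Since the map is a homeomorphism on the boundary, it is a degree-one homotopy equivalence of pairs. It therefore induces an isometry of the kind required in Theorem~\ref{thm:CP}.
\end{proof}

\begin{proposition}[topological type]\label{prop:top}
For every surgery system \(\ba\), there is a homeomorphism \((X,F_\ba)\to(X,F)\) preserving the markings. In particular, \(E^0(X,F_\ba)=\Mod(\Sigma)\).
\end{proposition}

\begin{proof}
Consider first \(N\cup U(a,J)\), which is obtained by knot surgery on a copy of \(R_a\) in a collar of \(\partial N\). The exceptional sphere meets \(N\) in a disk bounded by a fiber \(\beta\), with framing \(-1\) relative to the neighboring fibers. After an isotopy, this fiber lies over a point of \(a\) and the disk is a product in the collar.

Discard the annulus running from \(\partial N\) through \(\nu R_a\). What remains is a disk in \(N\setminus\operatorname{int}\nu R_a\) bounded by a copy of \(\beta\) in \(\partial\nu R_a\), with framing \(-1\) relative to the product framing. A neighborhood of this disk, together with \(\nu R_a\), is a copy of \(V_O\), and the surgery replaces it by \(V_J\). By Lemma~\ref{lem:fishtail}, \(N\cup U(a,J)\) is homeomorphic to \(N\) rel boundary.

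Apply this successively to the \(k\) layers of \(N_\ba\), beginning with the one adjacent to \(N\). We obtain a homeomorphism \(N_\ba\to N\) rel boundary, which extends over \(\nu F\) by the identity. The last assertion follows from Lemma~\ref{lem:flexible}.
\end{proof}

\section{The rim-class calculation in finite covers}\label{sec:covers}

\begin{convention}[characteristic covers]\label{conv:covers}
Let \(G'\subset G\) be a characteristic subgroup of finite index, and let \(\wt X\to X\) be the corresponding cover. Let \(\wt\Sigma\to\Sigma\) be the regular cover corresponding to \(\pi\cap G'\). Denote its degree by \(m\) and its genus by \(h=m(g-1)+1\).

Fix a component \(\wt F\cong\wt\Sigma\) of the preimage of \(F\). It is a symplectic surface of square \(-m\). Write \(\wt N\) for the exterior of this one component. The component of the preimage of \(\nu F\) containing \(\wt F\) also contains exactly one component \(\wt F_\ba\cong\wt\Sigma\) of the preimage of \(F_\ba\). Write \(\wt N_\ba\) for its exterior. We have \(\partial\wt N_\ba=\partial\wt N\).
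\end{convention}

\begin{lemma}\label{lem:crossing}
Let \(a,e\subset\Sigma\) be simple closed curves with positive geometric intersection number. For some choice of \(G'\), a lift of \(a\) and a lift of \(e\) have nonzero algebraic intersection number in \(\wt\Sigma\).
\end{lemma}

\begin{proof}
Take geodesic representatives in a hyperbolic metric, and represent them by elements of \(\pi\) with crossing axes. High powers of these elements generate a Schottky group. Its quotient is the interior of a one-holed torus, in which the two axes project to simple closed curves meeting once. By Scott's theorem \cite{Sco}, a compact neighborhood of these curves embeds in a finite cover of \(\Sigma\). In that cover, a lift of \(a\) and a lift of \(e\) meet exactly once. In any further finite cover, their full preimages have nonzero algebraic intersection, and so do some two components.

It remains to arrange that \(\pi\cap G'\) lies in a given finite-index subgroup \(H\subset\pi\). Shrink \(H\) so that it is characteristic in \(\pi\). Then \(H\rtimes\Gamma\) has finite index in \(G\). Let \(G'\) be the intersection of all subgroups of \(G\) of that index.
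\end{proof}

The next lemma is the reason for requiring the monodromy of \(B\) to be surjective.

\begin{lemma}\label{lem:null}
Every lift to \(\wt F\) of a simple closed curve on \(\Sigma\) is zero in \(H_1(\wt X;\Q)\).
\end{lemma}

\begin{proof}
Let \(e\) be the curve, chosen to miss \(*\). Let \(\wt e_1,\dots,\wt e_l\) be its lifts, and let \(V\subset H_1(\wt\Sigma;\Q)\) be their span. Choose \(\gamma\in\Gamma\) acting on \(\pi\) as the Dehn twist \(T_e\), and choose a positive multiple \(k\) of \(m\) with \(\gamma^k\in G'\).

The twist \(T_e^k\) lifts to a product of powers \(T_{\wt e_j}^{k_j}\) with all \(k_j>0\). This lift acts on \(\pi\cap G'\) as conjugation by \(\gamma^k\), which is inner in \(G'\). Hence \(H_1(\wt\Sigma;\Q)\to H_1(\wt X;\Q)\) vanishes on the image of
\[
\tau(x)=\sum_j k_j\,(x\cdot\wt e_j)\,\wt e_j .
\]
If \(\tau(x)=0\), then \(\sum_j k_j(x\cdot\wt e_j)^2=x\cdot\tau(x)=0\). Thus \(\ker\tau=V^\perp\), and \(\tau\) has rank \(\dim V\). Its image is therefore all of \(V\).
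\end{proof}

A smooth curve of bidegree \((2,h+1)\) in \(\CP^1\times\CP^1\) has genus \(h\) and square \(4h+4>m\). Blow up points on it until its square is \(m\), and let \(W\) be the exterior of the proper transform. For a gluing \(\psi:\partial\wt N\to\partial W\), put
\[
Z(\psi)=\wt N\cup_\psi W,
\qquad
Z_\ba(\psi)=\wt N_\ba\cup_\psi W.
\]
After rescaling, Theorem~\ref{thm:gompf} gives a symplectic form \(\omega\) on \(Z(\psi)\). The rim tori in \(\partial\wt N\) define a homomorphism
\[
\rho_\psi:H_1(\wt\Sigma;\Z)\longrightarrow A(Z(\psi)),
\]
whose image we denote by \(\mathcal R_\psi\).

\begin{lemma}[rim classes]\label{lem:rim-classes}
The following hold for every gluing \(\psi\).
\begin{enumerate}[label=(\roman*)]
\item If \(\wt e\) is a lift of a simple closed curve on \(\Sigma\), there is a class \(S_{\wt e}\in H_2(Z(\psi);\Q)\) such that \(\rho_\psi(x)\cdot S_{\wt e}=x\cdot\wt e\) for all \(x\).
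\item If \(\wt a\) is a lift of a nonseparating simple closed curve, then \(\rho_\psi(\wt a)\ne0\).
\item We have \(b^+(Z(\psi))>1\), and \([\omega]\) vanishes on \(\mathcal R_\psi\).
\end{enumerate}
\end{lemma}

\begin{proof}
The circle bundle \(\partial\wt N\) has nonzero Euler number, so its fiber is rationally null-homologous. Consequently \(H_1(\wt N;\Q)=H_1(\wt X;\Q)\) and \(H_1(W;\Q)=0\). By Lemma~\ref{lem:null}, a loop in \(\partial\wt N\) lying over \(\wt e\) bounds rational \(2\)-chains in both \(\wt N\) and \(W\). Their difference is a cycle, and \eqref{eq:rim-pairing} gives (i).

For (ii), choose a simple closed curve \(e\) meeting \(a\) transversely once. Some lift \(\wt e\) meets \(\wt a\). All of their intersection points lie over the same point of \(\Sigma\), so they have the same sign. Hence \(\rho_\psi(\wt a)\cdot S_{\wt e}\ne0\).

Apply this to two such pairs of curves in disjoint one-holed tori. We obtain two linearly independent rim classes. Rim tori can be pushed off the hypersurface \(\partial\wt N\), so these classes span an isotropic plane. It follows that \(b^+\ge2\). Finally, push a rim torus into the part of \(\wt N\) where \(\omega\) is the form of \(\wt X\). The torus is null-homologous in \(\wt X\), so its area is zero.
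\end{proof}

\begin{proposition}\label{prop:SW}
Let \(\ba\) be a surgery system, and put
\[
P_\ba(\psi)=\prod_{i}\ \prod_{\wt a}\Delta_{p_i}\bigl(t^{2\rho_\psi(\wt a)}\bigr)\in\Z[\mathcal R_\psi],
\]
where \(\wt a\) runs over the lifts of \(a_i\). Identify \(A(Z_\ba(\psi))\) with \(A(Z(\psi))\) in the natural way. Then
\[
\SW_{Z_\ba(\psi)}=\pm\SW_{Z(\psi)}\cdot P_\ba(\psi).
\]
Moreover, there is a class \(\kappa\) such that the part of \(\SW_{Z_\ba(\psi)}\) supported on the coset \(\kappa+\mathcal R_\psi\) is \(\pm t^\kappa P_\ba(\psi)\).
\end{proposition}

\begin{proof}
The group of each inserted knot exterior is normally generated by \(\beta\), which is trivial in \(G\). Thus each piece \(S^1\times E(J_{p_i})\) is covered only in the \(S^1\)-direction. It follows that \(\wt N_\ba\) is obtained from \(\wt N\) by knot surgery with \(J_{p_i}\) on the rim torus of every lift of \(a_i\). These tori are pairwise disjoint, since different values of \(i\) use different layers of the collar. By Lemma~\ref{lem:rim-classes}, we may apply Theorem~\ref{thm:FS} to them one at a time. This gives the first formula.

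Let \(\kappa=PD\,c_1(\mathfrak s_\omega)\). All classes in \(\kappa+\mathcal R_\psi\) have the same pairing with \([\omega]\). By Theorem~\ref{thm:taubes}, the part of \(\SW_{Z(\psi)}\) supported on this coset is \(\pm t^\kappa\). Multiplication by \(P_\ba(\psi)\) preserves each coset, and the second assertion follows.
\end{proof}

\section{The upper bound for rim-surgered fibers}\label{sec:upper}

We now pass from homology classes in covers to isotopy classes on \(\Sigma\).

\begin{proposition}[upper bound]\label{prop:upper}
Let \(\ba=((a_i,p_i))_i\) and \(\bb=((b_j,q_j))_j\) be surgery systems. Suppose that a diffeomorphism
\[
\Phi:(X,F_\ba)\longrightarrow(X,F_\bb)
\]
induces \(f\in\Mod(\Sigma)\). Then for each \(i\) there is a \(j\) such that \(p_i=q_j\) and \(f(a_i)\) is isotopic to \(b_j\) as an unoriented curve.
\end{proposition}

\begin{proof}
Fix a cover as in Convention~\ref{conv:covers}. Since \(G'\) is characteristic, \(\Phi\) lifts to \(\wt X\). After composing with a deck transformation, the lift carries \(\wt F_\ba\) to \(\wt F_\bb\). It therefore restricts to a diffeomorphism \(\wt N_\ba\to\wt N_\bb\). On the boundary, this is a bundle map \(\varphi\) covering a lift \(\wt f\) of \(f\).

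Choose a gluing \(\psi\), and write \(\rho=\rho_\psi\) and \(\mathcal R=\mathcal R_\psi\). Extending by the identity on \(W\) gives a diffeomorphism
\[
Z_\ba(\psi\varphi)\longrightarrow Z_\bb(\psi)
\]
which sends \(\rho_{\psi\varphi}(x)\) to \(\rho(\wt f_*x)\). The first part of Proposition~\ref{prop:SW}, applied to the source, shows that \(\SW_{Z_\bb(\psi)}\) is a multiple of
\[
Q=\prod_i\prod_{\wt a}\Delta_{p_i}\bigl(t^{2\rho(\wt f_*\wt a)}\bigr)\in\Z[\mathcal R].
\]
The part of \(\SW_{Z_\bb(\psi)}\) supported on any coset of \(\mathcal R\) is then also a multiple of \(Q\). The second part of Proposition~\ref{prop:SW}, applied to the target, gives
\begin{equation}\label{eq:divides}
Q\ \text{ divides }\ P_\bb(\psi)\quad\text{in }\Z[\mathcal R].
\end{equation}

For \(\xi\in\operatorname{Hom}(\mathcal R,\R)\), evaluate elements of \(\Z[\mathcal R]\) by \(t^v\mapsto e^{\xi(v)}\). Put \(\ell_p=\log((p+1)/p)\). If \(v\ne0\), the zero set of \(\Delta_p(t^{2v})\) is the union of the two affine hyperplanes \(2\xi(v)=\pm\ell_p\).

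Fix \(i\) and a lift \(\wt a\) of \(a_i\), and put \(u=\rho(\wt f_*\wt a)\). This class is nonzero by Lemma~\ref{lem:rim-classes}(ii). By \eqref{eq:divides}, the hyperplane \(2\xi(u)=\ell_{p_i}\) lies in the zero set of \(P_\bb(\psi)\). That set is a finite union of hyperplanes, so ours is one of them. Thus there are an index \(j\) and a lift \(\wt b\) of \(b_j\) with
\[
u=\pm\frac{\ell_{p_i}}{\ell_{q_j}}\,\rho(\wt b).
\]
Both classes are nonzero and integral, so \(\ell_{p_i}/\ell_{q_j}\) is rational. Hence \((p_i+1)/p_i\) and \((q_j+1)/q_j\) are positive integral powers of one rational number. Two consecutive positive integers are never both \(k\)-th powers with \(k\ge2\), so both exponents equal \(1\). We conclude that
\begin{equation}\label{eq:match}
p_i=q_j,
\qquad
\rho(\wt f_*\wt a)=\pm\rho(\wt b).
\end{equation}
Since the integers \(q_j\) are distinct, \(j\) depends only on \(i\), and not on the cover or the lift.

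Let \(e\subset\Sigma\) be a simple closed curve disjoint from \(b_j\), and let \(\wt e\) be a lift of \(e\). Pairing \eqref{eq:match} with \(S_{\wt e}\) gives
\[
\wt f_*\wt a\cdot\wt e=\pm\,\wt b\cdot\wt e=0.
\]
Every lift of \(f(a_i)\) has the form \(\wt f(\wt a)\), and the cover was arbitrary. By Lemma~\ref{lem:crossing}, \(f(a_i)\) has geometric intersection number zero with every such \(e\).

Taking \(e\) parallel to \(b_j\), we may isotope \(f(a_i)\) into \(\Sigma\setminus b_j\). Every essential nonperipheral curve in this surface has positive geometric intersection with some other curve in it. So \(f(a_i)\) is peripheral, and is isotopic to \(b_j\).
\end{proof}

\section{Framed disks and winding numbers}\label{sec:winding}

From now on, \((X,\omega)\) is an arbitrary closed symplectic \(4\)-manifold and \(C\subset X\) is a closed connected symplectic surface. Choose a compatible almost complex structure preserving \(TC\).

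\begin{definition}[spanning disk]\label{def:disk}
A spanning disk for an oriented simple closed curve \(c\subset C\) is a smoothly embedded disk \(D\subset X\) with \(D\cap C=\partial D=c\), whose inward normal \(n\) along \(c\) is nowhere tangent to \(C\).

Its framing \(\operatorname{fr}(D)\) is the Euler number of its normal bundle relative to the normal direction of \(c\) in \(C\). Its winding number \(w(D)\) is the Chern number of \(\det_{\mathbb C}TX|_D\) relative to the boundary section \(\dot c\wedge n\).
\end{definition}

The framing is preserved by diffeomorphisms of the pair, whereas the definition of \(w(D)\) uses the symplectic structure. A Lefschetz thimble has framing \(-1\).

\begin{lemma}[rim deformation]\label{lem:deformation}
Let \((Z,\Omega)\) be a symplectic \(4\)-manifold containing an open set \(C\times(0,u_0)\times S^1\) on which
\[
\Omega=\omega_C+du\wedge d\theta .
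\]
Let \(\eta\) be a closed \(1\)-form on \(C\), and let \(\chi(u)\) be a compactly supported function on \((0,u_0)\). Then
\[
\Omega_\lambda=\Omega+\lambda\,\eta\wedge\chi(u)\,du
\]
is symplectic for every \(\lambda\in\R\). All these forms have the same canonical spin\(^c\) structure.
\end{lemma}

\begin{proof}
The added form is closed and has square zero. Its product with \(\omega_C\) vanishes because \(C\) is two-dimensional, and its product with \(du\wedge d\theta\) also vanishes. Thus \(\Omega_\lambda^2=\Omega^2\). The canonical spin\(^c\) structure is constant along a path of symplectic forms.
\end{proof}

If \(\eta\) is dual to a curve \(a\subset C\) and \(\int\chi\,du=1\), then \(\eta\wedge\chi\,du\) is dual to the rim torus \(a\times S^1\), up to sign. The lemma therefore allows us to add an arbitrary real multiple of a rim class to \([\Omega]\).

\begin{proposition}\label{prop:winding}
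Suppose that \(C\cdot C\ge0\). If \(D\) is a spanning disk for a nonseparating curve \(c\subset C\) and \(\operatorname{fr}(D)=-1\), then \(w(D)=0\).
\end{proposition}

\begin{proof}
Blowing up points of \(C\) away from \(D\) changes neither \(\operatorname{fr}(D)\) nor \(w(D)\). We may therefore assume that \(C\cdot C=0\).

Since \(c\) is nonseparating, \(H^1(C;\Z)\to H^1(c;\Z)\) is onto. So the normal bundle of \(C\) has a trivialization in which \(n\) has degree zero along \(c\). Use this trivialization to identify a neighborhood of \(C\) symplectically with the product of \(C\) and a small disk. On the punctured disk, use polar coordinates \((u,\theta)\), with \(0<u<u_0\) and area form \(du\wedge d\theta\). After an isotopy of \(D\), and after decreasing \(u_0\), the disk \(D\) meets the punctured neighborhood in
\[
c\times(0,u_0)\times\{0\}.
\]

There is an orientation-preserving diffeomorphism \(\psi\) of \(C\) which carries \(c\) to itself and reverses the orientation of \(c\). We may take it to preserve area near \(c\), and then everywhere by Moser's theorem on the connected surface \(C\setminus c\). Glue two copies of \(X\setminus C\) along their punctured neighborhoods by the symplectomorphism
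\[
(x,u,\theta)\longmapsto(\psi(x),\,u_0-u,\,-\theta).
\]
The result is a closed symplectic manifold \((Z,\Omega)\) containing a neck as in Lemma~\ref{lem:deformation}. The two copies of \(D\) form a smoothly embedded sphere \(S\subset Z\).

The gluing reverses both \(\dot c\) and \(\partial_u\). Hence the orientations of the two disks agree, and so do the two sections \(\dot c\wedge\partial_u\). The normal directions of \(c\) in \(C\) agree up to sign. Adding the relative characteristic numbers gives
\begin{equation}\label{eq:sphere}
S\cdot S=2\operatorname{fr}(D)=-2,
\qquad
\langle c_1(Z),S\rangle=2w(D).
\end{equation}

Choose a curve \(a\subset C\) meeting \(c\) once. In the neck, take the rim torus \(R=a\times\{u\}\times S^1\) and a copy of \(C\) at an angle \(\theta\ne0\). Then
\[
R\cdot R=R\cdot C=C\cdot C=0,
\qquad
R\cdot S=\pm1,
\qquad
C\cdot S=0.
\]
Since \(C\) has positive area, \([R]\) and \([C]\) are linearly independent. They span an isotropic plane, so \(b^+(Z)\ge2\).

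Apply Lemma~\ref{lem:deformation} with \(\int_c\eta=1\) and \(\int\chi\,du=1\). Then
\[
\int_S\Omega_\lambda=\int_S\Omega\pm\lambda,
\]
and we choose \(\lambda\) to make this zero.

A smoothly embedded sphere of square \(-2\) gives an orientation-preserving diffeomorphism \(\sigma\) of \(Z\) which acts on cohomology by the reflection
\[
\sigma^*x=x+\langle x,S\rangle\,PD[S];
\]
see \cite{FrM}. Let \(\mathfrak s\) be the canonical spin\(^c\) structure of \(\Omega_\lambda\), so that \(c_1(\mathfrak s)=c_1(Z)\). Then \(\sigma^*\mathfrak s\) has nonzero Seiberg--Witten invariant. Since \(S\) has zero \(\Omega_\lambda\)-area,
\[
c_1(\sigma^*\mathfrak s)\cdot[\Omega_\lambda]=c_1(\mathfrak s)\cdot[\Omega_\lambda].
\]
Theorem~\ref{thm:taubes} gives \(\sigma^*\mathfrak s=\mathfrak s\). Therefore \(\langle c_1(Z),S\rangle\,PD[S]=0\). Evaluating on \(S\) and using \eqref{eq:sphere}, we obtain \(w(D)=0\).
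\end{proof}

\section{The upper bound for algebraic curves}\label{sec:algebraic}

Let \(C\) be a smooth connected curve in a simply connected smooth projective surface \(X\). Put
\[
L=\det TX\otimes\mathcal O(-C),
\]
so that adjunction identifies \(L|_C\) with \(TC\). Let \(r\ge1\) divide \(c_1(L)=-(K_X+C)\). Since \(X\) is simply connected, \(L\) has a topological \(r\)-th root \(M\), and both \(M\) and the isomorphism \(M^{\otimes r}\cong L\) are unique up to homotopy.

The \(r\)-th power map from \(M|_C\) to \(TC\) defines a cyclic cover of the unit tangent bundle \(UC\). This cover is classified by a class
\[
\phi\in H^1(UC;\Z/r)
\]
with value \(1\) on the fiber, which is the \(r\)-spin structure of the introduction. For an oriented simple closed curve \(c\), let \(\phi(c)\) be the value of \(\phi\) on the tangent lift of \(c\). For \(f\in\Mod(C)\), the class \(f^*\phi-\phi\) vanishes on the fiber, and so
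\begin{equation}\label{eq:difference}
f^*\phi-\phi\in H^1(C;\Z/r).
\end{equation}

\begin{lemma}\label{lem:phi}
If \(D\) is a spanning disk for \(c\), then \(\phi(c)\equiv w(D)\pmod r\).
\end{lemma}

\begin{proof}
Let \(\zeta\) be the section of \(\mathcal O(C)\) defining \(C\). On \(D\), it vanishes only along the boundary, and only to first order. Dividing it by a boundary defining function gives a nowhere zero section of \(\mathcal O(C)|_D\) which equals \(d\zeta(n)\) along \(c\). Under adjunction, \(\dot c\) corresponds to
\[
(\dot c\wedge n)\otimes d\zeta(n)^{-1}.
\]
Hence the Chern number of \(L|_D\) relative to \(\dot c\) is \(w(D)\).

Now trivialize \(M\) over \(D\). In the induced trivialization of \(L\), the section \(\dot c\) has degree \(w(D)\). The monodromy of its \(r\)-th roots is this degree modulo \(r\).
\end{proof}

\begin{proposition}[upper bound]\label{prop:upper-alg}
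If \(C\) is very ample, then \(E^\infty(X,C)\subseteq\Mod(C)[\phi]\).
\end{proposition}

\begin{proof}
Choose a Lefschetz pencil containing \(C\). Its vanishing cycles generate the kernel of \(H_1(C;\Z)\to H_1(X;\Z)\) \cite{Lam}, which here is all of \(H_1(C;\Z)\). The separating ones are null-homologous and can be omitted.

Let \(c\) be a nonseparating vanishing cycle. Its thimble \(D\), chosen to miss the base locus, is a spanning disk of framing \(-1\). If a diffeomorphism \(\Phi\) of \((X,C)\) induces \(f\), then \(\Phi(D)\) is a spanning disk of framing \(-1\) for \(\Phi(c)\). Since \(C\cdot C>0\), Proposition~\ref{prop:winding} and Lemma~\ref{lem:phi} apply to both disks. They give
\[
\phi(c)=0=\phi(f(c)).
\]
The class in \eqref{eq:difference} thus vanishes on a generating set of \(H_1(C;\Z)\). Hence \(f^*\phi=\phi\).
\end{proof}

\section{Proofs of the main theorems and a consequence}\label{sec:proofs}

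\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
Take \((X,F)\) from Section~\ref{sec:model}. It is smoothly flexible by Lemma~\ref{lem:flexible}. Choose nonseparating curves \(a_1,\dots,a_k\) whose Dehn twists generate \(\Mod(\Sigma)\), such as the Humphries curves \cite{FM}. For \(n\ge1\), put
\[
\ba_n=\bigl((a_1,nk+1),\dots,(a_k,nk+k)\bigr),
\qquad
F_n=F_{\ba_n}.
\]
By Proposition~\ref{prop:top}, the pair \((X,F_n)\) is homeomorphic to \((X,F)\), and \(F_n\) is topologically flexible.

Let \(f\in E^\infty(X,F_n)\). By Proposition~\ref{prop:upper}, \(f\) fixes the isotopy class of every \(a_i\). It therefore commutes with every \(T_{a_i}\), and is central. The center of \(\Mod(\Sigma)\) is trivial for \(g\ge3\) \cite{FM}, so \(f=1\).

If \(n\ne n'\), the systems \(\ba_n\) and \(\ba_{n'}\) have no integer in common. Proposition~\ref{prop:upper} then shows that \((X,F_n)\) and \((X,F_{n'})\) are not diffeomorphic.
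\end{proof}

For plane curves, we quote the following result. Salter \cite{Sal} proved the statement about vanishing cycles, and computed the monodromy group when \(d-3\) is odd. The remaining case follows from the theorem of Calderon and Salter \cite{CS} that, in genus at least \(5\), an \(r\)-spin mapping class group is generated by the twists about nonseparating curves of winding number zero.

\begin{theorem}[Salter, Calderon--Salter]\label{thm:salter}
Let \(d\ge5\). A nonseparating simple closed curve \(c\subset C_d\) is a vanishing cycle if and only if \(\phi_d(c)=0\). The monodromy group of the family of smooth plane curves of degree \(d\) is \(\Mod(C_d)[\phi_d]\).
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:plane}]
The first assertion is Proposition~\ref{prop:upper-alg}. A loop of smooth plane curves based at \(C_d\) extends to an ambient isotopy of \(\CP^2\), whose time-one map preserves \(C_d\) and induces the monodromy of the loop. By Theorem~\ref{thm:salter},
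\[
\Mod(C_d)[\phi_d]\subseteq E^\infty(\CP^2,C_d).
\]
Proposition~\ref{prop:upper-alg} gives the opposite inclusion.
\end{proof}

\begin{corollary}\label{cor:vanishing}
Let \(d\ge5\), and let \(c\subset C_d\) be a nonseparating simple closed curve. The following are equivalent:
\begin{enumerate}[label=(\roman*)]
\item \(c\) is a vanishing cycle of a nodal degeneration of plane curves;
\item \(c\) has a smooth spanning disk of framing \(-1\);
\item the Dehn twist \(T_c\) extends to a diffeomorphism of \((\CP^2,C_d)\);
\item \(\phi_d(c)=0\).
\end{enumerate}
In particular, no smooth plane curve of degree at least \(5\) is smoothly flexible.
\end{corollary}

\begin{proof}
Condition (i) implies (ii) by taking the thimble, and it implies (iii) by the Picard--Lefschetz theorem. Condition (ii) implies (iv) by Proposition~\ref{prop:winding} and Lemma~\ref{lem:phi}.

Suppose that (iii) holds, and choose a curve \(b\) meeting \(c\) once. The twist formula for winding numbers \cite{HJ} reads
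\[
\phi_d(T_c(b))=\phi_d(b)\pm\phi_d(c).
\]
By Theorem~\ref{thm:plane}, \(T_c\) preserves \(\phi_d\), and (iv) follows. Finally, (iv) implies (i) by Theorem~\ref{thm:salter}.

For the last assertion, choose three nonseparating curves bounding a pair of pants. With the boundary orientation, their winding numbers sum to \(\pm1\) \cite{HJ}. Since \(d-3\ge2\), one of the three is nonzero modulo \(d-3\). The twist about that curve does not extend smoothly.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AM} S.~Akbulut and R.~Matveyev, \emph{Exotic structures and adjunction inequality}, Turkish J. Math. \textbf{21} (1997).

\bibitem{BaS} I.~Banerjee and N.~Salter, \emph{Monodromy and vanishing cycles for sufficiently ample linear systems on simply connected surfaces}, preprint.

\bibitem{K3} R.~\.I.~Baykur, R.~Kirby and D.~Ruberman (eds.), \emph{K3: A new problem list in low-dimensional topology}, Amer. Math. Soc., 2026.

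\bibitem{BS} R.~\.I.~Baykur and N.~Sunukjian, \emph{Exotic knottings and symmetries of surfaces in 4-manifolds}, arXiv:2607.27751.

\bibitem{CS} A.~Calderon and N.~Salter, \emph{Higher spin mapping class groups and strata of Abelian differentials over Teichm\"uller space}, Adv. Math. \textbf{389} (2021).

\bibitem{CP} A.~Conway and M.~Powell, \emph{Embedded surfaces with infinite cyclic knot group}, Geom. Topol. \textbf{27} (2023).

\bibitem{Don} S.~K.~Donaldson, \emph{Polynomials, vanishing cycles and Floer homology}, in Mathematics: Frontiers and Perspectives, Amer. Math. Soc., 2000.

\bibitem{FM} B.~Farb and D.~Margalit, \emph{A primer on mapping class groups}, Princeton Univ. Press, 2012.

\bibitem{FS97} R.~Fintushel and R.~Stern, \emph{Surfaces in 4-manifolds}, Math. Res. Lett. \textbf{4} (1997).

\bibitem{FS98} R.~Fintushel and R.~Stern, \emph{Knots, links, and 4-manifolds}, Invent. Math. \textbf{134} (1998).

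\bibitem{FrM} R.~Friedman and J.~W.~Morgan, \emph{On the diffeomorphism types of certain algebraic surfaces. I}, J. Differential Geom. \textbf{27} (1988).

\bibitem{Gom} R.~E.~Gompf, \emph{A new construction of symplectic manifolds}, Ann. of Math. \textbf{142} (1995).

\bibitem{Hir02} S.~Hirose, \emph{On diffeomorphisms over surfaces trivially embedded in the 4-sphere}, Algebr. Geom. Topol. \textbf{2} (2002).

\bibitem{Hir05} S.~Hirose, \emph{Surfaces in the complex projective plane and their mapping class groups}, Algebr. Geom. Topol. \textbf{5} (2005).

\bibitem{HJ} S.~P.~Humphries and D.~Johnson, \emph{A generalization of winding number functions on surfaces}, Proc. London Math. Soc. \textbf{58} (1989).

\bibitem{Kob} T.~Koberda, \emph{Asymptotic linearity of the mapping class group and a homological version of the Nielsen--Thurston classification}, Geom. Dedicata \textbf{156} (2012).

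\bibitem{Lam} K.~Lamotke, \emph{The topology of complex projective varieties after S.~Lefschetz}, Topology \textbf{20} (1981).

\bibitem{LL} J.~Lehman and T.~Lewis, \emph{Flexible algebraic curves and fake vanishing cycles}, arXiv:2611.31551.

\bibitem{LM} P.~Lisca and G.~Mati\'c, \emph{Stein 4-manifolds with boundary and contact structures}, Topology Appl. \textbf{88} (1998).

\bibitem{MT} G.~Meng and C.~H.~Taubes, \emph{\(\underline{SW}=\) Milnor torsion}, Math. Res. Lett. \textbf{3} (1996).

\bibitem{Mon} J.~M.~Montesinos, \emph{On twins in the four-sphere. I}, Quart. J. Math. Oxford \textbf{34} (1983).

\bibitem{Niu1} W.~Niu, \emph{Extendable mapping classes of knotted surfaces obtained by rim surgery in \(S^4\)}, arXiv:2605.31383.

\bibitem{Niu2} W.~Niu, \emph{Embedded surfaces with trivial extendable mapping class groups in simply connected 4-manifolds}, arXiv:2608.01504.

\bibitem{Pyr} A.~Pyronneau, \emph{Knotted surfaces with simply-connected complements}, arXiv:2607.15165.

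\bibitem{Sal} N.~Salter, \emph{Monodromy and vanishing cycles in toric surfaces}, Invent. Math. \textbf{216} (2019).

\bibitem{Sco} P.~Scott, \emph{Subgroups of surface groups are almost geometric}, J. London Math. Soc. \textbf{17} (1978); correction, ibid. \textbf{32} (1985).

\bibitem{T94} C.~H.~Taubes, \emph{The Seiberg--Witten invariants and symplectic forms}, Math. Res. Lett. \textbf{1} (1994).

\bibitem{T95} C.~H.~Taubes, \emph{More constraints on symplectic forms from Seiberg--Witten invariants}, Math. Res. Lett. \textbf{2} (1995).

\bibitem{T01} C.~H.~Taubes, \emph{The Seiberg--Witten invariants and 4-manifolds with essential tori}, Geom. Topol. \textbf{5} (2001).

\bibitem{Thu} W.~P.~Thurston, \emph{Some simple examples of symplectic manifolds}, Proc. Amer. Math. Soc. \textbf{55} (1976).

\end{thebibliography}

\end{document}
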